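\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathbf g}
\newcommand{\Rp}{\mathbf R^+}

\title{Unobstructed desingularizations of non-K\"ahler Einstein orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact Einstein $4$-orbifold can be a limit of Einstein metrics bubbling out Eguchi-Hanson metrics without being K\"ahler, even locally. Our examples have holonomy $SO(4)$ and any number of $\R^4/\Z_2$ singularities. These can be desingularized independently of one another, and exactly one other singular point persists. This answers a question of Ozuch in the negative among orbifolds; the case where the approximating spaces are smooth stays open. The examples illustrate a general theorem: on a compact conformally K\"ahler Einstein orbifold which is not toric, the vanishing of Biquard's first obstruction is sufficient for desingularization. We also obtain moduli spaces of Einstein orbifold metrics with holonomy $SO(4)$ of arbitrarily large dimension.
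\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Riemannian metric $\g$ is Einstein when $\Ric(\g)=\Lambda\g$ for a constant $\Lambda$. On a closed $4$-manifold, a sequence of such metrics with bounded $\Lambda$, bounded diameter and volume bounded below subconverges to an Einstein orbifold, and Ricci-flat ALE spaces bubble out at its singular points \cite{and,bkn}. Much less is known about which orbifolds occur in this way. The basic case is the singularity $\R^4/\Z_2$, which we call a \emph{node}. By a recent theorem of Yan \cite{yan}, the only Ricci-flat ALE manifold that can replace a node is $T^*\mathbb S^2$ with the Eguchi-Hanson metric.

Let $\Rp$ be the curvature operator acting on selfdual $2$-forms. Biquard \cite{biq1} found that an Eguchi-Hanson metric can be glued at a node $p$, in the positive orientation, only if
\begin{equation}\label{first}
\det\Rp(p)=0 .
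\end{equation}
On asymptotically hyperbolic orbifolds, one can then correct all further errors by moving the conformal infinity. A compact orbifold offers no such freedom, and \eqref{first} is the first of infinitely many conditions. Ozuch \cite{ozu} computed the second one. Under a rigidity or transversality assumption, it forces $\Rp(p)$ to have eigenvalues $(\Lambda,0,0)$, as it does for a K\"ahler-Einstein metric. This suggests the following questions, the first of which is the one put forward in \cite{ozu}.
\begin{itemize}
\item Must a compact Einstein orbifold be K\"ahler if it is a limit of Einstein metrics bubbling out Eguchi-Hanson metrics?
\item Outside of the locally K\"ahler case, can all of the higher order obstructions vanish?
\item Can a compact $4$-dimensional Einstein metric with generic holonomy be deformed at all?
\end{itemize}
We answer the three questions for compact orbifolds with isolated singularities.

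\subsection*{The limit need not be K\"ahler}

\begin{thm}\label{A}
For every $n\geqslant1$ there is a compact Einstein $4$-orbifold $(M_o,\g_o)$ with $\Lambda>0$ and holonomy $SO(4)$, whose singular set consists of $n$ nodes and one other point, with the following property. Let $S$ be any set of nodes, and let $M$ be obtained from $M_o$ by gluing $T^*\mathbb S^2$ at the points of $S$. Then $M$ carries Einstein metrics $\g_t$ with holonomy $SO(4)$, for small $t>0$, which converge to $\g_o$ in the Gromov-Hausdorff sense as $t\to0$ and bubble out an Eguchi-Hanson metric at each point of $S$.
\end{thm}

The simplest non-K\"ahler limit is completely explicit. It is the surface $\{xy=u^2v^2\}$ in the weighted projective space $\PP(1,1,1,3)$, which has two nodes and one $\Z_3$ singularity. Its two nodes are desingularized simultaneously by the surfaces
$$xy=(u^2-t^2v^2)(v^2-t^2u^2).$$

\subsection*{The first obstruction is the only one}

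We call an Einstein orbifold \emph{conformally K\"ahler} if its metric is $s^{-2}g$, where $g$ is K\"ahler and has positive, nonconstant scalar curvature $s$. By \cite{der,leb1}, this is the form taken by compact Einstein metrics that are Hermitian but not K\"ahler. Our examples belong to this class, and in it the whole list of obstructions reduces to its first term.

\begin{thm}\label{B}
Let $(M_o,\g_o)$ be a compact conformally K\"ahler Einstein $4$-orbifold with isolated singularities and without an effective isometric action of a $2$-torus. Let $S$ be any set of nodes at which \eqref{first} holds for the complex orientation, and let $M$ be obtained by gluing $T^*\mathbb S^2$ at the points of $S$. Then $M$ carries conformally K\"ahler Einstein metrics $\g_t$, for small $t>0$, which converge to $\g_o$ in the Gromov-Hausdorff sense and bubble out an Eguchi-Hanson metric at each point of $S$.
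\end{thm}

\begin{rem}
At such a node, $\Rp(p)$ has eigenvalues $(\Lambda,0,0)$, in agreement with \cite{ozu}. Every gluing direction in the plane $\ker\Rp(p)$ is realized, and so are all ratios between the sizes of the bubbles; see Remark \ref{directions}.
\end{rem}

\subsection*{Large moduli spaces with generic holonomy}

\begin{thm}\label{C}
For every $k\geqslant2$ there is a compact $4$-orbifold with a single singular point, modeled on $\C^2/\Z_{2k-1}$, which carries a continuous family of pairwise non-homothetic Einstein metrics with holonomy $SO(4)$ depending on $4k-6$ real parameters.
\end{thm}

\subsection*{What about smooth desingularizations?}

The precise statements of \cite{ozu} concern approximation by smooth manifolds. \emph{We do not settle that case}, nor the Ricci-flat questions of \cite{ozu}, such as Page's question on $\mathbb T^4/\Z_2$. Our last singular point cannot be removed by the same method. Indeed, LeBrun and Ozuch \cite{lo} prove that smooth Einstein metrics with $\Lambda>0$, converging to a singular Hermitian orbifold with anti-selfdual bubbles, are eventually K\"ahler-Einstein.

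Theorem \ref{A} shows that the conclusion of \cite{lo} fails as soon as one orbifold point is allowed to persist. It also shows that the obstructions at the nodes, taken to all orders and combined with compactness, do not force the K\"ahler condition. A proof of K\"ahler rigidity would have to use the smoothness of the approximating spaces away from the bubbles.

\subsection*{Earlier work and strategy}

Nodes of K\"ahler-Einstein and constant scalar curvature K\"ahler surfaces were smoothed by Spotti \cite{spo} and Biquard-Rollin \cite{br}. Our gluing of extremal K\"ahler metrics adapts their construction and the scheme of \cite{aps,sze}. Producing Einstein metrics from extremal ones goes back to Derdzi\'nski \cite{der}, and was combined with gluing by Chen-LeBrun-Weber \cite{clw}. The explicit metrics of Section \ref{toric} are of the ambitoric type studied in \cite{acg}.

The new observation is the following. On a conformally K\"ahler Einstein orbifold, \eqref{first} says that the extremal Killing field has opposite weights at $p$. This field then survives the smoothing of the node, and the smoothing changes none of its equivariant characteristic numbers. The $L^2$-norm of the Bach tensor is such a number, so it remains exactly zero. No individual obstruction needs to be computed.

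\section{Main definitions}

\begin{note}
Einstein metrics are written in bold. Orbifolds have isolated singularities, and tensors on them are smooth in local covers. We write $\Delta=\operatorname{tr}\Hess$, $d^cf=-df\circ J$, and use $\circ$ as a superscript for trace-free parts.
\end{note}

\subsection{Conformally K\"ahler Einstein orbifolds}

Let $(X,g,J)$ be a K\"ahler orbifold surface with K\"ahler form $\omega$, Ricci form $\rho$ and scalar curvature $s$. A function $\mu$ is a \emph{Killing potential} if $K=J\nabla\mu$ is a Killing field, or equivalently if $\Hess\mu$ is $J$-invariant. In that case
\begin{equation}\label{killing}
\iota_K\omega=-d\mu,\qquad d\Delta\mu=-2\Ric(\nabla\mu,\cdot).
\end{equation}
At a zero of $K$ we have $\Delta\mu=2(w_1+w_2)$, where $w_1,w_2$ are the weights of $K$ in a local cover. If $\varphi$ is $K$-invariant, the Hamiltonian of $K$ for $\omega+dd^c\varphi$ is $\mu+d^c\varphi(K)$.

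When $s>0$, set
$$\kappa:=s^3+6s\Delta s-12|\nabla s|^2,\qquad B:=s\Ric^\circ+2\Hess^\circ s .$$
The metric $s^{-2}g$ has scalar curvature $\kappa$ and trace-free Ricci tensor $B/s$. Hence it is Einstein exactly when $B=0$, and then $s$ is a Killing potential. The tensor $W^+_g$ has eigenvalues $(s/6,-s/12,-s/12)$, so for $s^{-2}g$ we have
\begin{equation}\label{Rplus}
\Rp=\tfrac1{12}\operatorname{diag}(\kappa+2s^3,\ \kappa-s^3,\ \kappa-s^3).
\end{equation}

\begin{lem}\label{basic}
Let $(X,s^{-2}g)$ be a compact conformally K\"ahler Einstein orbifold. Then $\kappa$ is a positive constant, and $X$ is a rational projective surface with $H^1(X,\mathcal O)=H^2(X,\mathcal O)=0$. At a critical point $p$ of $s$, and in particular at a singular point, the following are equivalent:
\begin{enumerate}
\item $\det\Rp(p)=0$;
\item $s(p)^3=\kappa$;
\item the weights of $J\nabla s$ at $p$ are opposite.
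\end{enumerate}
\end{lem}

\begin{proof}
Evaluating at a minimum of $s$ gives $\kappa>0$. As in \cite{leb1}, the equation $B=0$ shows that $\rho+dd^c\log s$ is the $(1,1)$-form of the positive definite tensor
$$\Big(\frac s6+\frac{\kappa}{12s^2}\Big)g+\frac{|ds|^2g-ds\otimes ds-d^cs\otimes d^cs}{s^2}.$$
So $X$ is a del Pezzo surface with quotient singularities. Such a surface is projective and rational, and the two cohomology groups vanish. The equivalences follow from \eqref{Rplus} and from $\kappa-s^3=6s\Delta s$ at $p$.
\end{proof}

\subsection{Gibbons-Hawking and Eguchi-Hanson metrics}\label{GH}

Fix $u_1,\dots,u_k\in\C$, not necessarily distinct, and let
$$Y_t:=\Big\{(x,y,u)\in\C^3:\ xy=\prod_{i=1}^k(u-tu_i)\Big\}.$$
The circle acts by $(e^{i\theta}x,e^{-i\theta}y,u)$. Its fixed points are the points $(0,0,tu_i)$. At a root of multiplicity $l$, the local group is $\Z_l$ and the weights are $(1/l,-1/l)$.

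Put $r_i:=(m^2+|u-tu_i|^2)^{1/2}$, and define $m=m(x,y,u,t)\in\R$ by
$$|x|^2-|y|^2=\prod_i(r_i+m)-\prod_i(r_i-m).$$
The right side is increasing in $m$, with positive derivative when all $r_i>0$. Therefore
$$\phi_t:=\sum_i r_i$$
is smooth in $(x,y,u,t)$ wherever all $r_i>0$.

On $Y_t$ we have $|x|^2=\prod(r_i+m)$. So $\phi_t$ is the Legendre transform in $m$ of the function $\sum_i(m\log(r_i+m)-r_i)$, which is harmonic in $(m,u)\in\R^3$. Thus $dd^c\phi_t$ is, up to scale, the Gibbons-Hawking metric with potential $\sum 1/r_i$ \cite{gh,hit}. It is a complete Ricci-flat K\"ahler orbifold metric on $Y_t$.

For $t=0$, the substitution $(x,y,u)=(z_1^k,z_2^k,z_1z_2)$ identifies $Y_0$ with $\C^2/\Z_k$, and $\phi_0=\frac k2|z|^2$. For $k=2$, $u_1\ne u_2$ and $t\neq0$, we get the Eguchi-Hanson metric on $Y_t\cong T^*\mathbb S^2$.

We will use the dilations $D_\lambda(x,y,u):=(\lambda^kx,\lambda^ky,\lambda^2u)$ and the radius
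$$r:=\big((|x|^2+|y|^2)^2+|u|^{2k}\big)^{1/4k},$$
which is homogeneous of degree one. They satisfy
\begin{equation}\label{scaling}
D_\lambda Y_{t/\lambda^2}=Y_t,\qquad \phi_t\circ D_\lambda=\lambda^2\phi_{t/\lambda^2}.
\end{equation}

\subsection{Equivariant deformations}

Let $(X,s^{-2}g)$ be a compact conformally K\"ahler Einstein orbifold. Assume that
$$s=\alpha+\beta\mu,\qquad\beta\neq0,$$
where $K=J\nabla\mu$ generates a circle action. Let $G=\mathbb S^1\times H$ act on $(X,g)$ by holomorphic isometries extending this action, with $H$ finite. Let $S$ be a finite set of fixed points of the circle, on which $H$ acts freely.

\begin{defn}[Equivariant deformation]\label{deformation}
An \emph{equivariant deformation} of $X$ along $S$ is a proper holomorphic map $\mathcal X\to\mathbb D$ to a disc, with fibers $X_t$ and $X_0=X$, together with a holomorphic action of $G$ preserving the fibers, such that:
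\begin{enumerate}
\item near each $p\in S$, the family is isomorphic, compatibly with the circle actions, to a neighborhood of the origin in a family $(Y_t)_t$ of Section \ref{GH};
\item away from these neighborhoods, the map is locally a projection $\C^2/\Gamma\times\mathbb D\to\mathbb D$;
\item $\mathcal X$ carries a $G$-invariant closed $(1,1)$-form $\Theta$, with smooth local potentials and with a Hamiltonian $\mu_\Theta$ for $K$, such that $[\Theta|_X]=[\omega]$.
\end{enumerate}
\end{defn}

By the $dd^c$-lemma, $\omega=\Theta|_X+dd^c\varphi_0$ with $\varphi_0$ invariant. We normalize $\mu_\Theta$ so that $\mu=\mu_\Theta+d^c\varphi_0(K)$. For any invariant K\"ahler form $\Theta|_{X_t}+dd^c\varphi$, we always use the Hamiltonian $\mu_\Theta+d^c\varphi(K)$. At fixed points it agrees with $\mu_\Theta$, which is locally constant on the fixed set of $\mathcal X$.

\section{Vanishing of all the obstructions}

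The main step is the following statement.

\begin{prop}\label{main}
Let $\mathcal X$ be an equivariant deformation of $X$ along $S$. Assume that every $G$-invariant Killing potential of $g$ is a linear combination of $1$ and $\mu$. Then, for small $t>0$, the fiber $X_t$ carries a conformally K\"ahler Einstein metric $\g_t=s_t^{-2}g_t$, with $g_t$ in the class $[\Theta|_{X_t}]$, such that:
\begin{enumerate}
\item $s_t=\alpha+\beta\mu_t$, where $\mu_t$ is the Hamiltonian of $K$;
\item the Einstein constant of $\g_t$, and the push-forward of $dv_{g_t}$ by $s_t$, are the same as for $t=0$;
\item $\g_t\to s^{-2}g$ in the Gromov-Hausdorff sense, and smoothly away from $S$;
\item near $p\in S$, the metrics $t^{-1}\g_t$ converge to a multiple of the Gibbons-Hawking metric on $Y_1$.
\end{enumerate}
If $S$ is empty, the disc may be replaced by a ball of any dimension. Then $\g_t$ exists for all small $t$ and depends continuously on $t$.
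\end{prop}

\subsection{A criterion for the Einstein equation}

We use the localization formula for circle actions on compact orbifolds \cite{mei}. If $\xi$ is an invariant form with $(d+\iota_K)\xi=0$, then $\int\xi$ is a sum over the components of the fixed set. Up to a universal constant, an isolated fixed point $p$ with local group $\Gamma_p$ contributes
$$\frac{\xi_{[0]}(p)}{|\Gamma_p|\,w_1w_2}.$$
A fixed curve $D$ contributes a linear combination of $\xi_{[0]}|_D$ and $\int_D\xi_{[2]}$. The coefficients depend only on the weight and degree of the normal bundle of $D$. Here $\xi_{[j]}$ is the part of $\xi$ of degree $j$.

\begin{lem}\label{criterion}
Let $(X,g)$ be a compact K\"ahler orbifold surface with $s=\alpha+\beta\mu>0$, where $\beta\neq0$ and $\mu$ is the Hamiltonian of an isometric circle action. If $\kappa$ takes the same value $\kappa_0$ at all fixed points, then $s^{-2}g$ is Einstein.
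\end{lem}

\begin{proof}
The tensor $B$ is $J$-invariant and trace-free, so $\psi:=B(J\cdot,\cdot)$ is anti-selfdual. The Bianchi identity and \eqref{killing} give
$$\dive(s\Ric^\circ)=\Ric(\nabla s,\cdot),\qquad
\dive\Hess^\circ s=\tfrac34d\Delta s+\Ric(\nabla s,\cdot)=-\tfrac12\Ric(\nabla s,\cdot).$$
Hence $\dive B=0$, and $\psi$ is closed. Using \eqref{killing} again,
$$d\kappa=3s^2ds+6(\Delta s)ds-12s\Ric(\nabla s,\cdot)-24\Hess s(\nabla s,\cdot)=-12B(\nabla s,\cdot)=12\beta\,\iota_K\psi .$$
So $h:=(\kappa_0-\kappa)/12\beta$ satisfies $(d+\iota_K)(\psi+h)=0$.

Apply localization to $(\psi+h)^2$. Its parts of degree $0$ and $2$ are $h^2$ and $2h\psi$, and both vanish on the fixed set. Therefore $\int|\psi|^2dv_g=-\int\psi\wedge\psi=0$, that is, $B=0$.
\end{proof}

\begin{lem}\label{automatic}
Let $\mathcal X$ be an equivariant deformation and let $t$ be small. Suppose that an invariant K\"ahler metric $g_t$ in $[\Theta|_{X_t}]$ has scalar curvature $s_t=\alpha_t+\beta_t\mu_t$. Then $(\alpha_t,\beta_t)=(\alpha,\beta)$, the metric $s_t^{-2}g_t$ is Einstein, and item (2) of Proposition \ref{main} holds.
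\end{lem}

\begin{proof}
Put $\nu_t:=-\frac12\Delta\mu_t$. By \eqref{killing}, the forms $\omega_t+\mu_t$ and $\rho_t+\nu_t$ are closed for $d+\iota_K$. We claim that the integral of any polynomial in these two forms is the same on $X_t$ as on $X$.

Away from $S$, the fixed components persist with the same local groups, weights, normal degrees, periods of $\omega_t$ and $\rho_t$, and values of $\mu_t$. The values of $\nu_t$ there are determined by the weights.

A point $p\in S$ of type $\C^2/\Z_k$ splits into fixed points of types $\C^2/\Z_{l_j}$, with $\sum l_j=k$. At $p$ and at each of these points, the Hamiltonian equals $\mu(p)$, and $\nu_t=0$ because the weights are opposite. Finally,
$$\frac1{|\Gamma|w_1w_2}=\frac{1}{l\cdot\frac1l\cdot(-\frac1l)}=-l$$
is additive in $l$. This proves the claim.

Apply the claim to $(\omega_t+\mu_t)^{j+2}$ for $j\geqslant0$, and to $(\rho_t+\nu_t)(\omega_t+\mu_t)^{j+1}$ for $j=0,1$. Since $\int\nu_t\,dv_{g_t}=0$, we find that the integrals
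$$\int\mu_t^j\,dv_{g_t}\quad(j\geqslant0),\qquad \int s_t\,dv_{g_t},\qquad\int s_t\mu_t\,dv_{g_t}$$
do not depend on $t$. They determine $(\alpha_t,\beta_t)$, and also the push-forward of the volume by $s_t$. In particular $s_t$ has the same range as $s$, so it is positive.

At a fixed point we have $\kappa_t=s_t^3+12\beta s_t(w_1+w_2)$. By the description above, this equals the value of $\kappa$ at the corresponding fixed point of $X$. Since $\kappa$ is constant on $X$, Lemma \ref{criterion} applies.
\end{proof}

It remains to construct metrics $g_t$ as in Lemma \ref{automatic}.

\subsection{Approximate metrics}\label{approx}

Put $\epsilon:=\sqrt t$. We make the following choices at one point $p$ of each $H$-orbit in $S$, and transport them by $H$.

On the local cover $\C^2$ at $p$, take a circle-invariant potential for $\omega$. By invariance, its Taylor polynomial of degree three is
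$$c+\operatorname{Re}(c'z_1z_2)+a_1|z_1|^2+a_2|z_2|^2 .$$
We drop the pluriharmonic part. We then arrange $a_1=a_2$ by a change of coordinates $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$, which preserves the family $Y_t$. Thus
$$\omega=dd^c(a\phi_0+\eta),\qquad a>0,\qquad |\nabla^j\eta|\leqslant C_jr^{4-j}.$$

Choose a smooth retraction of a dilation-invariant neighborhood of $Y_0\setminus\{0\}$ in $\C^3$ onto $Y_0\setminus\{0\}$, commuting with the dilations and the circle. Use it to extend $\eta$. Then $\eta\circ D_\lambda=\mathcal O(\lambda^4)$ in every $C^j$ norm near $Y_0\cap\{\frac12\leqslant r\leqslant2\}$. By \eqref{scaling}, the neighborhood contains $Y_t\cap\{r\geqslant C\epsilon\}$.

Write $\Theta=dd^c\vartheta$ near $p$, with $\vartheta$ smooth and invariant. On $X$, the function $\varphi_0+\vartheta-a\phi_0-\eta$ is invariant and pluriharmonic. It is therefore the real part of a holomorphic function of $u$, and we absorb it into $\vartheta$.

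Let $\chi$ be a cut-off function with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. On $X_t$ near $p$, set
$$\varphi^A_t:=a\phi_t+\chi(r/\sqrt\epsilon)\,\eta-\vartheta .$$
Away from $S$, let $\varphi_t^A$ be the restriction of a fixed smooth invariant extension of $\varphi_0$ to $\mathcal X$. We patch the two definitions by a fixed invariant partition of unity, at a fixed small distance from $S$.

\begin{defn}[Approximate metric]
We set $\omega_t^A:=\Theta|_{X_t}+dd^c\varphi^A_t$, and denote by $g^A_t$ and $\mu_t^A$ the associated metric and Hamiltonian. We let $r_D$ be a weight function comparable to $\epsilon+r$ near $S$ and to $1$ elsewhere.
\end{defn}

Near $p$ we have $\omega_t^A=dd^c(a\phi_t+\chi\eta)$, and $\mu^A_t=\mu(p)+d^c(a\phi_t+\chi\eta)(K)$. The norms $\|\cdot\|_0$ and $\|\cdot\|_4$ below are defined in Appendix \ref{spaces}.

\begin{lem}\label{error}
For small $t$, the form $\omega_t^A$ is K\"ahler and has uniformly bounded geometry at scale $r_D$. Moreover $|\nabla^j\mu_t^A|\leqslant C_jr_D^{2-j}$ for $j\geqslant1$, and
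$$E_t:=s(g_t^A)-\alpha-\beta\mu_t^A\qquad\text{satisfies}\qquad\|E_t\|_0\leqslant C\epsilon^{7/4}.$$
\end{lem}

\begin{proof}
All the estimates below hold together with their scaled derivatives.

\emph{The region $r\leqslant\sqrt\epsilon$.} Here $g_t^A$ is the Ricci-flat model. So $E_t=\mathcal O(1)$.

\emph{The region $r\sim\lambda\geqslant\sqrt\epsilon$.} Rescale by $D_\lambda$. The surface becomes $Y_{t/\lambda^2}$, and the potential becomes
$$a\phi_{t/\lambda^2}+\chi\,\lambda^{-2}\eta\circ D_\lambda .$$
If $r\leqslant2\sqrt\epsilon$, the second term is $\mathcal O(\lambda^2)$. Scaling back gives $E_t=\mathcal O(1)$.

If $r\geqslant2\sqrt\epsilon$, then $\chi=1$. The surface $Y_{t/\lambda^2}$ and the function $\phi_{t/\lambda^2}$ differ from $Y_0$ and $\phi_0$ by $\mathcal O(t/\lambda^2)$. So the rescaled metric differs from the rescaled $g$ by $\mathcal O(t/\lambda^2)$. Since $s=\alpha+\beta\mu$, scaling back gives $E_t=\mathcal O(\epsilon^2r^{-4})$.

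\emph{Away from $S$.} The family is smoothly trivial there, and $g_t^A-g$ and $E_t$ are $\mathcal O(t)$.

In each region we obtain $r_D^{7/2}|E_t|\leqslant C\epsilon^{7/4}$. The other assertions follow from the same descriptions.
\end{proof}

\subsection{Perturbation to Einstein metrics}

\begin{proof}[Proof of Proposition \ref{main}]
We look for a $G$-invariant function $\varphi$ and real numbers $\dot\alpha,\dot\beta$ such that
\begin{equation}\label{eq}
s(\omega_t^A+dd^c\varphi)=(\alpha+\dot\alpha)+(\beta+\dot\beta)\big(\mu_t^A+d^c\varphi(K)\big).
\end{equation}
Write $v=(\varphi,\dot\alpha,\dot\beta)$ and $\|v\|:=\|\varphi\|_4+|\dot\alpha|+|\dot\beta|$. Equation \eqref{eq} reads $E_t+L_tv+Q_t(v)=0$, where
\begin{equation}\label{L}
L_tv=-\Delta^2\varphi-2\langle\Ric,\Hess\varphi\rangle-\beta\langle\nabla\mu_t^A,\nabla\varphi\rangle-\dot\alpha-\dot\beta\mu_t^A
\end{equation}
is computed with $g_t^A$, and $Q_t$ collects the nonlinear terms.

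The scaled $C^{2,\gamma}$ norm of $dd^c\varphi$ is at most $Cr_D^{-3/2}\|\varphi\|_4\leqslant C\epsilon^{-3/2}\|\varphi\|_4$. Scalar curvature is a smooth function of the $2$-jet of the metric. Hence, for $\|v\|,\|v'\|\leqslant c\,\epsilon^{3/2}$,
$$\|Q_t(v)-Q_t(v')\|_0\leqslant C\epsilon^{-3/2}\big(\|v\|+\|v'\|\big)\|v-v'\| .$$
By Lemma \ref{inverse}, $L_t$ has an inverse bounded independently of $t$. By Lemma \ref{error}, the map $v\mapsto-L_t^{-1}(E_t+Q_t(v))$ is therefore a contraction of a ball of radius $C\epsilon^{7/4}$, for small $t$.

Its fixed point solves \eqref{eq} and is smooth by elliptic regularity. The resulting K\"ahler metric $g_t$ differs from $g_t^A$ by $\mathcal O(\epsilon^{1/4})$ in the scaled $C^{2,\gamma}$ norm. Lemma \ref{automatic} shows that $\g_t=s_t^{-2}g_t$ is Einstein and gives (1) and (2).

Items (3) and (4) hold for $g_t^A$, with $g$ as the limit in (3), and hence for $g_t$. They pass to $\g_t$ because $s_t\to s$ away from $S$, and $s_t=s(p)+\mathcal O(r_D^2)+o(1)$ near $p\in S$.

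If $S$ is empty, no weights are needed. The argument is then the implicit function theorem at $t=0$, as in \cite{ls}, and it works with any number of parameters.
\end{proof}

\subsection{Smoothing the nodes}

\begin{proof}[Proof of Theorem \ref{B}]
Write $X=M_o$ and $\g_o=s^{-2}g$. Killing fields of $g$ preserve $s$, hence $\g_o$. Since there is no isometric $2$-torus action, $J\nabla s$ generates a circle. For the same reason, every circle-invariant Killing potential is a combination of $1$ and $\mu$. By Proposition \ref{main} with $G=\mathbb S^1$, it suffices to construct an equivariant deformation which is $xy=u^2-c_pt^2$ near each $p\in S$, for given $c_p\in\C^*$.

\emph{An invariant function.} By Lemma \ref{basic}, $S$ is contained in the level set $\Sigma:=\{s^3=\kappa\}=\{\mu=\mu_0\}$, and every fixed point on $\Sigma$ has opposite weights. Linearizing the action at $p\in S$ gives coordinates $xy=u^2$ as in Section \ref{GH}.

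The circle action extends to an algebraic action of $\C^*$, in which $\R_+$ acts by the gradient flow of $\mu$. So each orbit meets $\Sigma$ in at most one circle. Since $X$ is rational, the theorems of Rosenlicht and L\"uroth give an invariant rational function $U$ whose general fiber is the closure of one orbit.

The function $U$ is a holomorphic map to $\PP^1$ near $\Sigma$. Indeed, at a fixed point with opposite weights, an invariant meromorphic function depends on a single invariant coordinate. Every orbit passing close to a point of $\Sigma$, other than the finitely many converging to it, crosses $\Sigma$ close to that point. Therefore $U:\Sigma/\mathbb S^1\to\PP^1$ is open. It is generically injective, hence injective.

We may assume that $U$ is finite on $S$. By injectivity, $U-U(p)$ has no zero on $\Sigma\setminus\{p\}$. It may also be taken as the coordinate $u$ near $p$, after multiplying $y$ by a unit.

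\emph{Regluing.} Choose small invariant neighborhoods $B_p'\Subset B_p$ of the points of $S$. For a small $\delta>0$, set
$$X^\pm:=\{\pm(\mu-\mu_0)>-\delta\}\setminus\bigcup_p\overline{B_p'},\qquad
\lambda_t:=\prod_{p\in S}\Big(1-\frac{c_pt^2}{(U-U(p))^2}\Big).$$
Then $x\neq0$ on $X^+\cap B_p$ and $y\neq0$ on $X^-\cap B_p$. On $X^+\cap X^-$, the function $\lambda_t$ is invariant, holomorphic, and equal to $1+\mathcal O(t^2)$.

Glue $X^-$ to $X^+$ by $z\mapsto\lambda_t(z)\cdot z$, using the $\C^*$-action. Replace $B_p$ by the corresponding neighborhood in $\{xy=u^2\lambda_t\}$. Attach it to $X^+$ through the coordinates $(x,u)$, and to $X^-$ through $(y,u)$. These three identifications are compatible, because $x=\lambda_t\,u^2/y$. They commute with the circle and tend to the original ones as $t\to0$.

After shrinking the pieces slightly, we obtain a proper family $\mathcal X\to\mathbb D$. Near $p$, the function $u^2\lambda_t$ is $u^2-c_pt^2$ times a unit, which we absorb into $y$. So conditions (1) and (2) of Definition \ref{deformation} hold.

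\emph{The form $\Theta$.} For a small disc, $\mathcal X$ retracts onto $X$. Moreover $H^2(\mathcal X,\mathcal O)=0$, by Lemma \ref{basic} and semicontinuity. Thus $[\omega]$ is the restriction of a real combination of Chern classes of line bundles on $\mathcal X$. Let $\Theta$ be the same combination of curvature forms, averaged over the circle. It has a Hamiltonian because $H^1(\mathcal X,\R)=H^1(X,\R)=0$.
\end{proof}

\begin{rem}\label{directions}
By \eqref{Rplus}, the plane $\ker\Rp(p)$ is spanned by the real and imaginary parts of the holomorphic volume form. On the bubble $xy=u^2-c_p$, the K\"ahler form is exact. The period of the holomorphic volume form over the $2$-sphere is a fixed multiple of $\sqrt{c_p}$. So the Eguchi-Hanson parameter, called $\zeta$ in \cite{ozu}, runs through all nonzero vectors of $\ker\Rp(p)$ as $c_p$ runs through $\C^*$.
\end{rem}

\section{Examples with generic holonomy}

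\subsection{The surfaces $X_f$}

Fix $k\geqslant2$ and put $b:=2k-1$. For a nonzero binary form $f$ of degree $2k$, let
$$X_f:=\{[u:v:x:y]:\ xy=f(u,v)\}\subset\PP(1,1,1,b).$$
The circle acts by $[u:v:e^{i\theta}x:e^{-i\theta}y]$. Its fixed points are the following.
\begin{itemize}
\item The smooth point $o^+=[0:0:1:0]$, with weights $(-1,-1)$. It is the origin of the chart $\{x=1\}\cong\C^2$, with coordinates $(u,v)$.
\item The point $o^-=[0:0:0:1]$, with weights $(1/b,1/b)$. It is the origin of the chart $\{y=1\}\cong\C^2/\Z_b$, where $\Z_b$ acts by scalars.
\item The points $[u:v:0:0]$ with $f(u,v)=0$. A root of multiplicity $l$ gives a point of type $\C^2/\Z_l$ with weights $(1/l,-1/l)$.
\end{itemize}
Thus the singular points are $o^-$ and the multiple roots, and double roots are nodes.

By adjunction, $c_1(X_f)=c_1(\mathcal O(2))$, and all our K\"ahler metrics lie in the class $2\pi c_1$. In every family of such surfaces, we take for $\Theta$ a suitable multiple of a Fubini-Study form, pulled back by an equivariant projective embedding of $\PP(1,1,1,b)$.

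\begin{lem}\label{kernel}
Let $g$ be an invariant K\"ahler metric on $X_f$. In each of the following cases, every $G$-invariant Killing potential is a combination of $1$ and $\mu$.
\begin{enumerate}
\item $f$ has at least three distinct roots, and $G=\mathbb S^1$.
\item $f=u^kv^k$, and $G$ is generated by the circle and the involution $u\leftrightarrow v$.
\end{enumerate}
\end{lem}

\begin{proof}
Such a potential gives a holomorphic Killing field $V$ commuting with $G$. In the chart $\{x=1\}$, it commutes with scalar multiplication, so it is linear in $(u,v)$.

The flow of $V$ commutes with $\C^*$ and fixes each fixed point of the circle. So it preserves the line over each root of $f$, since this line consists of the points flowing to the corresponding fixed point. In both cases, $V$ is then scalar, that is, a real combination of $K$ and $JK$. The field $JK=-\nabla\mu$ is not Killing, so $V$ is a multiple of $K$.
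\end{proof}

\subsection{An explicit toric orbifold}\label{toric}

Put $T:=b+1+b^{-1}$ and $s_0:=12/T$.

\begin{prop}\label{base}
The surface $X_{u^kv^k}$ carries a conformally K\"ahler Einstein metric $s^{-2}g$ with $[\omega]=2\pi c_1$. It is invariant under the circle and under $u\leftrightarrow v$, and it has the following properties.
\begin{enumerate}
\item The function $z:=s/s_0$ is affine in $\mu$, and $\kappa=s_0^3$.
\item The volume of $g$ is $8\pi^2(1+b^{-1})$.
\item The push-forward of $dv_g$ by $z$ has a tent-shaped density: it is linear on $[b^{-1},1]$ and on $[1,b]$, continuous, and zero at $b^{-1}$ and $b$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The polygon.} The surface is toric. In the coordinates $(u,v)$ of the chart $\{x=1\}$, its fan has rays
$$(1,0),\quad(0,1),\quad(-k,1-k),\quad(1-k,-k).$$
Let $\xi_1,\xi_2$ be the dual coordinates, and put $Z:=-\frac12(\xi_1+\xi_2)$ and $Y:=\frac12(\xi_1-\xi_2)$. Then $\mu=2Z$. The anticanonical polygon $P$ is defined by the nonnegativity of the four functions
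$$L_1^\pm:=1-Z\pm Y,\qquad L_2^\pm:=1+bZ\mp Y .$$

We use the following result of Guillemin and Abreu \cite{abr}. Let $\Phi$ be a function on the interior of $P$ such that
\begin{itemize}
\item $\Hess\Phi>0$,
\item $\Phi-\frac12\sum L_i^\pm\log L_i^\pm$ is smooth on $P$, and
\item $\det\Hess\Phi\cdot\prod L_i^\pm$ is smooth and positive on $P$.
\end{itemize}
Then $g=\Phi_{ij}d\xi_id\xi_j+\Phi^{ij}d\theta_id\theta_j$ extends to a K\"ahler orbifold metric on the toric surface, in the class $2\pi c_1$. Its scalar curvature is $s=-\Delta\log\det(\Phi^{ij})$.

\emph{Coordinates.} Define $\theta_0\in(0,\frac\pi8)$ by $\tan(\frac\pi4+2\theta_0)=b$, and let $N:=\sqrt{1+b^2}$. Consider the affine coordinates $z:=1+(b-1)Z$ and $w:=(b-1)Y/N$. For $\sigma,\tau\in[-\theta_0,\theta_0]$, set
$$\Psi:=\tfrac\pi4+\sigma+\tau,\qquad z=\cot\Psi,\qquad w=\frac{\sin(\sigma-\tau)}{\sin\Psi}.$$
This map is injective, and its Jacobian has absolute value $2\cos(\sigma-\tau)/\sin^3\Psi>0$. The functions
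$$\ell^\pm_\theta:=\tfrac12\big(\cos(\tfrac\pi4+2\theta)-z\sin(\tfrac\pi4+2\theta)\pm w\big)$$
are affine in $(z,w)$. They factor as
$$\ell_\theta^+=\frac{\sin(\sigma-\theta)\cos(\tau-\theta)}{\sin\Psi},\qquad
\ell_\theta^-=\frac{\sin(\tau-\theta)\cos(\sigma-\theta)}{\sin\Psi}.$$
Since $L_1^\pm=\frac{2N}{b-1}\ell^\pm_{-\theta_0}$ and $L_2^\pm=-\frac{2N}{b-1}\ell^\pm_{\theta_0}$, the square is mapped diffeomorphically onto $P$.

\emph{The metric.} Let
$$F(\theta):=\cos2\theta_0\cos4\theta-\cos4\theta_0\cos2\theta=(\cos2\theta-\cos2\theta_0)(2\cos2\theta_0\cos2\theta+1).$$
This function is even, positive on $(-\theta_0,\theta_0)$, and has simple zeros at $\pm\theta_0$. Define
$$c:=\frac{NF'(-\theta_0)}{b-1}=\frac{2\sqrt2\,bT}{N^2},\qquad
\Phi:=c\int_0^\sigma\frac{\ell_\theta^+}{F(\theta)}\,d\theta+c\int_0^\tau\frac{\ell_\theta^-}{F(\theta)}\,d\theta .$$
The integrands vanish at the upper endpoints. Differentiating twice in the affine coordinates therefore gives
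$$\Hess\Phi=c\,\frac{\cos(\sigma-\tau)}{\sin\Psi}\Big(\frac{d\sigma^2}{F(\sigma)}+\frac{d\tau^2}{F(\tau)}\Big).$$
So $\det(\Phi^{ij})$ is a constant multiple of $F(\sigma)F(\tau)/\sin^4\Psi$.

The simple poles of $1/F$ produce the terms $\frac12L_i^\pm\log L_i^\pm$ in $\Phi$, by the choice of $c$. Hence the three conditions above hold. The symmetry $\sigma\leftrightarrow\tau$ induces the involution $u\leftrightarrow v$.

\emph{The scalar curvature.} The Riemannian measure of $g$ projects to a multiple of Lebesgue measure on $P$. Therefore
$$c\,s=-\frac{\sin^3\Psi}{\cos(\sigma-\tau)}\Big[\partial_\sigma\frac{F'(\sigma)-4F(\sigma)\cot\Psi}{\sin^2\Psi}+\partial_\tau\frac{F'(\tau)-4F(\tau)\cot\Psi}{\sin^2\Psi}\Big]
=-\frac{\mathcal D F}{\sin\Psi\cos(\sigma-\tau)},$$
where
$$\mathcal DF:=\sum_{\theta\in\{\sigma,\tau\}}\Big(\sin^2\Psi\,F''(\theta)-6\sin\Psi\cos\Psi\,F'(\theta)+(4\sin^2\Psi+12\cos^2\Psi)F(\theta)\Big).$$
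The addition formulas give
$$\mathcal D(\cos2\theta)=24\cos(\sigma-\tau)\cos\Psi\cos\tfrac\pi4,\qquad
\mathcal D(\cos4\theta)=24\cos(2\sigma-2\tau)\cos\tfrac\pi2=0 .$$
Since $\cos4\theta_0=2b/N^2$, we obtain $s=12\sqrt2\,c^{-1}\cos4\theta_0\cdot z=s_0z$. This is positive, because $z\in[b^{-1},b]$.

\emph{The Einstein equation.} We have $s=s_0\big(1+\frac{b-1}2\mu\big)$. So at a fixed point
$$\kappa=s_0^3\Big(z^3+\tfrac12T(b-1)(w_1+w_2)\,z\Big).$$
The pair $(z,w_1+w_2)$ equals $(b,-2)$ at $o^+$, equals $(b^{-1},2b^{-1})$ at $o^-$, and equals $(1,0)$ at the two roots. Since $bT(b-1)=b^3-1$, we get $\kappa=s_0^3$ in each case. Lemma \ref{criterion} shows that $s^{-2}g$ is Einstein.

Finally, $P$ is a kite with vertices $(Z,Y)=(1,0),\ (0,\pm1),\ (-b^{-1},0)$, and $d\xi_1d\xi_2=2\,dZ\,dY$. This gives (2) and (3).
\end{proof}

\subsection{Holonomy}

\begin{lem}\label{holonomy}
Let $f$ have at least two distinct roots. Let $\g=s^{-2}g$ be a conformally K\"ahler Einstein metric on $X_f$ with the same $\kappa$, and the same push-forward of $dv_g$ by $s$, as in Proposition \ref{base}. Then the holonomy of $\g$ on the regular part is $SO(4)$.
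\end{lem}

\begin{proof}
A proper connected subgroup of $SO(4)$ fixes a nonzero vector, or a complex structure compatible with one of the two orientations. A local parallel vector field is impossible since $\Lambda>0$. A local parallel complex structure would force $|W^+|^2\equiv\kappa^2/24$ or $|W^-|^2\equiv\kappa^2/24$. The first is false, since $|W^+_{\g}|^2=s^6/24$ is not constant.

Suppose that the second holds. The integral $\int|W^+|^2$ is conformally invariant, and $dv_\g=s^{-4}dv_g$. So the Gauss-Bonnet formula gives
$$8\pi^2\chi_{\mathrm{orb}}(X_f)=\frac1{24}\int\big(s^2+2\kappa^2s^{-4}\big)dv_g=\frac{s_0^2}{24}\int\big(z^2+2z^{-4}\big)dv_g .$$
For the tent-shaped density, the mean of $z^2$ is $T(T-1)/6$ and the mean of $z^{-4}$ is $T/3$. Hence
$$\chi_{\mathrm{orb}}(X_f)=\Big(1+\frac1b\Big)\Big(1+\frac3T\Big)=1+\frac1b+\frac{3(b+1)}{b^2+b+1}.$$
On the other hand, let $l_j$ be the multiplicities of the roots of $f$. There are at least two of them, and $\sum l_j=b+1$. The Poincar\'e-Hopf formula for $K$ gives
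$$\chi_{\mathrm{orb}}(X_f)=1+\frac1b+\sum_j\frac1{l_j}\geqslant1+\frac1b+\frac4{b+1}.$$
This is a contradiction, because $4(b^2+b+1)-3(b+1)^2=(b-1)^2>0$.
\end{proof}

\subsection{Desingularizations}

Given $u_1,\dots,u_k\in\C$, consider the forms
\begin{equation}\label{family}
f_t:=\prod_{i=1}^k(u-tu_iv)(v-tu_iu).
\end{equation}
They are invariant under $u\leftrightarrow v$, which exchanges the two roots of $f_0=u^kv^k$. In the chart $v=1$, near $u=0$, the product $\prod(1-tu_iu)$ is a unit, and we absorb it into $y$. Thus $(X_{f_t})_t$ is an equivariant deformation along the two roots, with $G=\mathbb S^1\times\Z_2$.

By Propositions \ref{main} and \ref{base} and Lemma \ref{kernel}(2), the surface $X_{f_t}$ has a conformally K\"ahler Einstein metric for small $t>0$. By Proposition \ref{main}(2) and Lemma \ref{holonomy}, this metric has holonomy $SO(4)$. The same is true of all metrics obtained from it by further applications of Proposition \ref{main} within the surfaces $X_f$.

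\begin{exmp}
Taking $k=2$ and $(u_1,u_2)=(1,-1)$ gives the example of the introduction. The explicit non-K\"ahler metric of Proposition \ref{base} on $\{xy=u^2v^2\}$ is a limit of Einstein metrics with a single singular point $\C^2/\Z_3$, which bubble out two Eguchi-Hanson metrics.
\end{exmp}

\begin{proof}[Proof of Theorem \ref{A}]
We first note a general fact. Suppose that $X_f$ carries one of the metrics above, and that $f$ has at least three distinct roots. Choose some double roots of $f$, and linear coordinates in which they are $[a_j:1]$. Replace each corresponding factor $(u-a_jv)^2$ by $(u-a_jv)^2-c_jt^2v^2$, with $c_j\neq0$. This defines an equivariant deformation along the chosen nodes, with $G=\mathbb S^1$. By Lemma \ref{kernel}(1), Proposition \ref{main} applies to it. So these nodes are desingularized by Einstein metrics with holonomy $SO(4)$, which bubble out Eguchi-Hanson metrics.

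Now take $k=2n+1$. In \eqref{family}, let the $u_i$ consist of $n$ distinct values taken twice and one further value. For a fixed small $t>0$, the form $f_t$ has $2n$ double roots and two simple roots. Desingularize $n$ of its nodes as above, and fix one of the resulting orbifolds as $(M_o,\g_o)$. Its singular set consists of $n$ nodes and the point $o^-$, and its holonomy is $SO(4)$. Applying the general fact to any set of its nodes proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take the $u_i$ distinct in \eqref{family}, and fix a small $t>0$. Then $f_t$ has $2k\geqslant4$ simple roots. Apply Proposition \ref{main} with $S=\emptyset$. It gives Einstein metrics $\g_f$ with holonomy $SO(4)$ for all $f$ near $f_t$, depending continuously on $f$. The underlying orbifolds are diffeomorphic, and their only singular point is $o^-$.

These metrics have the same Einstein constant, so a homothety from $\g_f$ to $\g_{f'}$ is an isometry. It preserves orientation, because the local group $\Z_b$ at $o^-$ acts trivially on $\Lambda^-$ but not on $\Lambda^+$. It therefore preserves $W^+$, hence the function $s$, the metric $g$, and $J$ up to sign.

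So it preserves the gradient flow of $s$. In particular it preserves the chart $\{x=1\}$, which is the basin of the maximum $o^+$, and it is linear or antilinear there. It also maps the lines over the roots of $f$ to the lines over the roots of $f'$. Thus the two sets of roots differ by a M\"obius transformation, possibly composed with complex conjugation.

Sets of $2k$ distinct points of $\PP^1$, modulo these transformations, form an orbifold of real dimension $4k-6$. A small local slice at a generic point gives the required family.
\end{proof}

\appendix

\section{Function spaces and the linear estimate}\label{spaces}

We keep the notation of Section \ref{approx} and the assumptions of Proposition \ref{main}. Fix $\gamma\in(0,1)$. We denote by $[\,\cdot\,]_\gamma$ the H\"older seminorm for $g_t^A$ on balls of radius a small multiple of $r_D$, taken in local covers.

\begin{defn}[Weighted norms]
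For functions on $X_t$, set
\begin{align*}
\|h\|_0&:=\sup\ r_D^{7/2}\big(|h|+r_D^\gamma[h]_\gamma\big),\\
\|\varphi\|_4&:=\sup\Big(\sum_{j=1}^4r_D^{\,j-1/2}|\nabla^j\varphi|+r_D^{7/2+\gamma}[\nabla^4\varphi]_\gamma\Big).
\end{align*}
\end{defn}

Choose a maximum and a minimum point of $\mu$ on $X$. They are not in $S$, whose points are saddles. Continue them to points $o_t^\pm\in X_t$. We only consider $G$-invariant functions, and we require $\varphi(o_t^\pm)=0$. Since $r_D^{-1/2}$ is integrable in the radial direction, we then have $\sup|\varphi|\leqslant C\|\varphi\|_4$.

\begin{lem}\label{inverse}
For small $t$, the operator $L_t$ of \eqref{L} is an isomorphism, and $\|v\|\leqslant C\|L_tv\|_0$ with $C$ independent of $t$.
\end{lem}

\begin{proof}
On invariant functions, $\Delta^2$ plus lower order terms has index zero. We have imposed two conditions and added two parameters, so $L_t$ has index zero. It therefore suffices to prove the estimate.

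Apply Schauder estimates at scale $r_D$ to $\varphi$ minus its value at the center of the ball. They give
\begin{equation}\label{schauder}
\|v\|\leqslant C\big(\|L_tv\|_0+|\dot\alpha|+|\dot\beta|+\sup r_D^{1/2}|\nabla\varphi|\big).
\end{equation}
Suppose that $t_n\to0$, $\|v_n\|=1$ and $\|L_{t_n}v_n\|_0\to0$.

\emph{The limit on the orbifold.} A subsequence converges in $C^4_{loc}(X\setminus S)$ to some $(\varphi,\dot\alpha,\dot\beta)$. Since $\beta\nabla\mu=\nabla s$, the limit satisfies
$$\mathcal L\varphi=-\dot\alpha-\dot\beta\mu,\qquad\text{where}\qquad
\mathcal L\varphi:=\Delta^2\varphi+2\langle\Ric,\Hess\varphi\rangle+\langle\nabla s,\nabla\varphi\rangle .$$
This is the Lichnerowicz operator of $g$. It is selfadjoint, and its kernel consists of the Killing potentials \cite{ls}.

Near $p\in S$ we have $|\nabla^j(\varphi-\varphi(p))|\leqslant Cr^{1/2-j}$ for $0\leqslant j\leqslant4$. When we integrate by parts against a test function, the boundary terms on the sphere of radius $r$ are $\mathcal O(r^{1/2})$. So the equation holds weakly across $p$, and $\varphi$ is smooth.

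Pairing the equation with $\dot\alpha+\dot\beta\mu\in\ker\mathcal L$ gives $\dot\alpha=\dot\beta=0$. Then $\varphi$ is a $G$-invariant Killing potential, hence an affine function of $\mu$. It vanishes at a maximum and at a minimum of $\mu$, so $\varphi=0$.

\emph{The limit on the bubble or the neck.} By \eqref{schauder}, there are points $x_n$ with $r_D(x_n)^{1/2}|\nabla\varphi_n(x_n)|\geqslant c>0$. By the previous step, $\lambda_n:=r_D(x_n)\to0$. Rescale the metric by $\lambda_n^{-2}$, and consider the functions $\lambda_n^{-1/2}(\varphi_n-\varphi_n(x_n))$.

Along a subsequence, $t_n/\lambda_n^2\to t_\infty\in[0,\infty)$. The metrics converge to the Ricci-flat model on $Y_{t_\infty}$, away from the vertex if $t_\infty=0$. By Lemma \ref{error}, the lower order terms of \eqref{L} disappear in the limit. We obtain a nonconstant function $\tilde\varphi$ with
$$\Delta^2\tilde\varphi=0,\qquad|\nabla^j\tilde\varphi|\leqslant C(\sqrt{t_\infty}+r)^{1/2-j}\quad(1\leqslant j\leqslant4).$$
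If $t_\infty=0$, it extends smoothly across the vertex, as in the previous step.

In all cases, $\Delta\tilde\varphi$ is harmonic and tends to zero at infinity, so it vanishes. By the Bochner formula, $|\nabla\tilde\varphi|^2$ is then subharmonic. It also tends to zero at infinity, so $\tilde\varphi$ is constant. This contradiction proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abr} M. Abreu, \emph{K\"ahler metrics on toric orbifolds}, J. Differential Geom. 58 (2001).

\bibitem{and} M. T. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).

\bibitem{acg} V. Apostolov, D. M. J. Calderbank, P. Gauduchon, \emph{Ambitoric geometry I}, J. Reine Angew. Math. 721 (2016); \emph{II}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{aps} C. Arezzo, F. Pacard, M. Singer, \emph{Extremal metrics on blowups}, Duke Math. J. 157 (2011).

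\bibitem{bkn} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

\bibitem{biq1} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).

\bibitem{br} O. Biquard, Y. Rollin, \emph{Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians}, Adv. Math. 285 (2015).

\bibitem{clw} X. Chen, C. LeBrun, B. Weber, \emph{On conformally K\"ahler, Einstein manifolds}, J. Amer. Math. Soc. 21 (2008).

\bibitem{der} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).

\bibitem{gh} G. W. Gibbons, S. W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B 78 (1978).

\bibitem{hit} N. J. Hitchin, \emph{Polygons and gravitons}, Math. Proc. Cambridge Philos. Soc. 85 (1979).

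\bibitem{leb1} C. LeBrun, \emph{Einstein metrics on complex surfaces}, in Geometry and Physics (Aarhus, 1995), Dekker, 1997.

\bibitem{lo} C. LeBrun, T. Ozuch, \emph{Desingularizations of conformally K\"ahler, Einstein orbifolds}, arXiv:2601.19215.

\bibitem{ls} C. LeBrun, S. R. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. 4 (1994).

\bibitem{mei} E. Meinrenken, \emph{Symplectic surgery and the Spin$^c$-Dirac operator}, Adv. Math. 134 (1998).

\bibitem{ozu} T. Ozuch, \emph{Higher order obstructions to the desingularization of Einstein metrics}, Camb. J. Math. 9 (2021), 901--976.

\bibitem{spo} C. Spotti, \emph{Deformations of nodal K\"ahler-Einstein del Pezzo surfaces with discrete automorphism groups}, J. Lond. Math. Soc. 89 (2014).

\bibitem{sze} G. Sz\'ekelyhidi, \emph{On blowing up extremal K\"ahler manifolds}, Duke Math. J. 161 (2012).

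\bibitem{yan} H. Yan, \emph{The order-two case of the Bando-Kasue-Nakajima conjecture}, arXiv:2612.35439.

\end{thebibliography}

\end{document}
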